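# Gaussian correlation inequalities for pseudoconvex domains, gamma vectors and Wishart minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gaussian correlation inequality for all balanced pseudoconvex domains in $\mathbb C^n$ and determine the equality cases. As a consequence, Royen's inequality for multivariate gamma vectors extends from boxes to all logarithmically convex lower sets. This holds for every integer number of degrees of freedom from two upwards and for large real ones, and it fails between one and two. We also prove the correlation conjecture of Genest, Ouimet and Richards for principal minors of Wishart matrices. For real symmetric convex sets we obtain a one-parameter family of inequalities whose limit is Royen's.

## 1. Known results

Split $n=n_1+n_2$. For a positive semidefinite matrix $R$, put
$$R_\tau=\begin{pmatrix}R_{11}&\tau R_{12}\\ \tau R_{21}&R_{22}\end{pmatrix},\qquad 0\le\tau\le1 .$$
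For real $R\succ0$, let $\Gamma_n(\alpha,R)$ be the law on $[0,\infty)^n$ with Laplace transform $\det(I+RT)^{-\alpha}$, where $T=\operatorname{diag}(t_i)$, whenever this law exists.

Royen [1] proved that $X=(X^{(1)},X^{(2)})\sim\Gamma_n(\alpha,R)$ satisfies
$$P(X^{(1)}\in K_1,\ X^{(2)}\in K_2)\ \ge\ P(X^{(1)}\in K_1)\,P(X^{(2)}\in K_2)\tag{1}$$
when $K_1,K_2$ are **boxes** $\prod[0,x_i]$ with $x_i>0$, and $2\alpha\in\mathbb N$ or $2\alpha>n-2$. The inequality is strict if $R_{12}\ne0$. The case $2\alpha=1$ gives the Gaussian correlation inequality $\gamma(K\cap L)\ge\gamma(K)\gamma(L)$ for symmetric convex sets.

The main later advances are the following.

- Royen [2] enlarged the non-integer range to $2\alpha>\lfloor (n-1)/2\rfloor$, still for boxes.
- De, Nadimpalli and Servedio [3] obtained a remainder term, and Milman [4] gave a new proof.
- Nakamura and Tsuji [5] replaced symmetry by a barycenter condition and found the equality cases. Milman, Nakamura and Tsuji [6] then proved $\gamma(K)\gamma(L)\le\gamma(K\cap L)\gamma(K+L)$. All of [3–6] assume convexity.
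- Barthe and Cordero-Erausquin [7] proved $\operatorname{Cov}_\gamma(u,w)\ge0$ for plurisubharmonic (psh) functions on $\mathbb C^n$, one of which is circular: $u(e^{i\theta}z)=u(z)$. This is the complex analogue of Hu's inequality for convex functions. It does not apply to indicators of sets.
- Genest, Ouimet and Richards [8, §3] conjectured that Royen's theorem remains true when the diagonal entries of a Wishart matrix are replaced by disjoint principal minors.

## 2. New results

A domain $\Omega\subset\mathbb C^k$ is *balanced* if $\zeta\Omega\subset\Omega$ whenever $|\zeta|\le1$. A *pseudoconvex weight* is a function $f=1_\Omega e^{-V}$, where $\Omega$ is a balanced pseudoconvex domain and $V\ge0$ is circular and psh on $\Omega$. A typical non-convex example is the indicator of $\{|p_1|<1,\dots,|p_N|<1\}$, where the $p_j$ are nonconstant homogeneous polynomials.

For a function $f$ on $\mathbb C^k$ or $\mathbb R^k$, define the subspaces
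$$I_f=\{v:\ f(\cdot+\zeta v)=f\text{ a.e. for every scalar }\zeta\},\qquad E_f=I_f^\perp .$$
Up to a null set, $f$ depends only on the projection onto $E_f$.

**Theorem 1 (pseudoconvex correlation inequality).** Let $R\succeq0$ be Hermitian with $R_{11},R_{22}\succ0$. Let $(Z_1,Z_2)$ be a circularly symmetric complex Gaussian vector with covariance $R_\tau$. For pseudoconvex weights $f,g$, put $\Psi(\tau)=E f(Z_1)g(Z_2)$. Then $\Psi$ is continuous on $[0,1]$, and:

- if $u^*R_{12}w=0$ for all $u\in E_f$ and $w\in E_g$, then $\Psi$ is constant;
- otherwise $\Psi'(\tau)>0$ for all $0<\tau<1$.

In particular, take all four blocks of $R$ equal to $I$. For the standard Gaussian measure $\gamma$ and **any two balanced pseudoconvex domains** in $\mathbb C^k$,
$$\gamma(\Omega_1\cap\Omega_2)\ge\gamma(\Omega_1)\gamma(\Omega_2).$$
Equality holds exactly when, up to null sets, the domains are cylinders over mutually orthogonal complex subspaces.

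Nonempty strict sublevel sets of circular psh functions are balanced and pseudoconvex. Hence such functions $u,w$ satisfy
$$\gamma(u<s,\ w<t)\ge\gamma(u<s)\,\gamma(w<t)\qquad\text{for all }s,t .$$
Integrating in $s,t$ recovers the covariance inequality of [7], since a non-circular $w$ may be replaced there by its circular average. Integrating against $e^{-s-t}$ instead, and iterating, gives
$$\int\prod_j|p_j|^{-a_j}\,d\gamma\ \ge\ \prod_j\int|p_j|^{-a_j}\,d\gamma\qquad(a_j\ge0)$$
for nonzero homogeneous polynomials $p_j$. The case of positive powers is in [7].

Next, call a Borel function $f:(0,\infty)^k\to[0,1]$ a *lower weight* if it is nonincreasing in each variable and $s\mapsto f(e^{s_1},\dots,e^{s_k})$ is log-concave. The indicator of a lower set $K$ is a lower weight exactly when $\log K$ is convex. This includes boxes, convex lower sets, and sets such as $\{x_1x_2\le t\}$ and $\{x_1x_2+x_3x_4\le t\}$.

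**Theorem 2 (gamma vectors).** Let $X\sim\Gamma_n(\alpha,R_\tau)$, where $R=(r_{ij})\succ0$ and
$$2\alpha\in\{2,3,4,\dots\}\quad\text{or}\quad 2\alpha>\lfloor (n+3)/2\rfloor .$$
For lower weights $f,g$, the expectation $Ef(X^{(1)})g(X^{(2)})$ is nondecreasing in $\tau$. It is strictly increasing if there are $i\le n_1<j$ such that $r_{ij}\neq0$, $f$ depends on $x_i$, and $g$ depends on $x_j$ (dependence is understood modulo null sets).

In particular, (1) holds for **all logarithmically convex lower sets**. This extension is false for every $\alpha\in[\frac12,1)$, already when $n=3$.

For $n\ge6$, Theorem 2 covers every value of $\alpha$ in [1] except $2\alpha=1$, where the extension is false.

**Theorem 3 (Wishart minors).** Let $S$ be a real $n\times n$ Wishart matrix with scale matrix $R_\tau/2$, where $R\succ0$. Let it have $\nu$ degrees of freedom, where $\nu\in\mathbb N$ or $\nu>n-1$. Let $\mathcal K_1,\mathcal K_2$ be Borel sets of positive semidefinite matrices of sizes $n_1,n_2$. Suppose that $\{x: Y+xx^{\mathsf T}\in\mathcal K_j\}$ is convex for every $Y\succeq0$. Then $P(S_{11}\in\mathcal K_1,S_{22}\in\mathcal K_2)$ is nondecreasing in $\tau$.

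In particular, for every such Wishart matrix, every partition $J_1,\dots,J_d$ of $\{1,\dots,n\}$, all $t_i>0$ and $1\le k<d$,
$$P\Big(\bigcap_{i\le d}\{\det S_{J_i}\le t_i\}\Big)\ge P\Big(\bigcap_{i\le k}\{\det S_{J_i}\le t_i\}\Big)\,P\Big(\bigcap_{i>k}\{\det S_{J_i}\le t_i\}\Big).\tag{2}$$
This is the conjecture of [8], in its full range. For $\nu>n-1$, the inequality is strict unless the scale matrix has a zero block between the two groups of indices.

The classical real case has a different extension.

**Theorem 4 (distances to convex sets).** Let $K,L\subset\mathbb R^n$ be nonempty closed symmetric convex sets, let $G\sim N(0,I)$, and let $d_K$ denote the distance to $K$. For every $\lambda>0$,
$$E e^{-\lambda d_{K\cap L}(G)^2}\ \ge\ Ee^{-\lambda d_K(G)^2}\;Ee^{-\lambda d_L(G)^2}.$$

Letting $\lambda\to\infty$ gives Royen's inequality. Letting $\lambda\to0$ gives
$$E\,d_{K\cap L}(G)^2\le E\,d_K(G)^2+E\,d_L(G)^2 .$$
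The corresponding pointwise inequality fails, for example for two lines meeting at a small angle.

**Scope.** We do not enlarge the range of $\alpha$ for boxes, and our results do not contain those of [5, 6]. To my knowledge Theorems 1–4 are new. The very recent preprint [11] applies subharmonicity to product inequalities. I have not been able to consult its text and cannot exclude some overlap with it.

## 3. A determinant formula for arbitrary potentials

We treat $\mathbb F=\mathbb R$ and $\mathbb F=\mathbb C$ together. Put
$$(\beta,m)=(\tfrac12,3)\ \text{ for }\mathbb R,\qquad(\beta,m)=(1,2)\ \text{ for }\mathbb C,$$
so that $m\beta=\beta+1$. A function on $\mathbb F^n$ is *invariant* if it is unchanged when its argument is multiplied by a scalar of modulus one.

Let $\gamma_R$ be the law of $R^{1/2}\xi$, where $\xi$ has density proportional to $e^{-|x|^2}$ on $\mathbb F^n$. For $T\succeq0$,
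$$\int e^{-x^*Tx}\,d\gamma_R=\det(I+RT)^{-\beta}.$$
Write $\gamma_R^{m}$ for the law of an $n\times m$ matrix with independent columns of law $\gamma_R$.

For smooth $V$, let $HV=\frac12\nabla^2V$ in the real case and $HV=(\partial^2V/\partial\bar z_j\partial z_k)_{j,k}$ in the complex case. Thus $HV\succeq0$ means that $V$ is convex or psh, respectively. Let $\mathcal EV(x)=\frac d{dt}V(tx)|_{t=1}$, and let $\sigma$ be the uniform probability measure on the unit sphere of $\mathbb F^m$. For $X\in\mathbb F^{n\times m}$, define
$$h_V(X)=\int\Big(V+\frac1{2\beta}\mathcal EV\Big)(Xu)\,d\sigma(u),\qquad A_V(X)=\int HV(Xu)\,d\sigma(u).$$
Both are linear in $V$, and $HV\succeq0$ implies $A_V\succeq0$.

**Lemma 5.** If $V(x)=p(|v^*x|^2)$ with $p$ smooth, then
$$h_V(X)=p(|v^*X|^2),\qquad A_V(X)=p'(|v^*X|^2)\,vv^* .$$

*Proof.* Put $Dp(y)=p(y)+\beta^{-1}yp'(y)$. Direct differentiation gives
$$V+\tfrac1{2\beta}\mathcal EV=(Dp)(|v^*x|^2),\qquad HV=(D(p'))(|v^*x|^2)\,vv^* .$$
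Under $\sigma$, the variable $|v^*Xu|^2$ has the law of $|v^*X|^2|u_1|^2$. Moreover $|u_1|^2$ has law $\mathrm{Beta}(\beta,(m-1)\beta)=\mathrm{Beta}(\beta,1)$. Averaging therefore inverts $D$:
$$\int_0^1(Dp)(yt)\,\beta t^{\beta-1}dt=\int_0^1\frac d{dt}\big(t^\beta p(yt)\big)\,dt=p(y).$$
Apply this to $p$ and to $p'$. ∎

**Proposition 6.** Let $V:\mathbb F^n\to\mathbb R$ be smooth and invariant, with
$$|\nabla V(x)|+|\nabla^2V(x)|\le C(1+|x|)^{1/2}.\tag{3}$$
For $R\succ0$ and Hermitian $B$,
$$\frac d{dt}\Big|_{0}\int e^{-V}d\gamma_{R+tB}=-\beta\int e^{-h_V(X)}\,\frac d{dt}\Big|_{0}\det\big(I+(R+tB)A_V(X)\big)\,d\gamma_R^{m}(X).\tag{4}$$

No convexity is assumed. This matters because the proof expands $V$ into ridge functions with coefficients of both signs.

*Proof.* The left side of (4) is $\int e^{-V}d\dot\gamma$, where the signed measure $\dot\gamma=\frac d{dt}|_0\gamma_{R+tB}$ is a quadratic polynomial times $\gamma_R$.

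*Step 1: finite sums of ridge functions.* This step is Royen's Laplace transform computation [1]. Fix $v_1,\dots,v_N\in\mathbb F^n$, and write $y_j(x)=|v_j^*x|^2$ and $y_j(X)=|v_j^*X|^2$. The polynomial
$$P_t(s)=\det\Big(I+(R+tB)\sum_j s_jv_jv_j^*\Big)$$
is affine in each $s_j$, since $v_jv_j^*$ has rank at most one. Hence
$$\dot P(s):=\partial_tP_t(s)|_{t=0}=\sum_{J\subset\{1,\dots,N\}}c_J\prod_{j\in J}s_j .$$
We claim that
$$\int F(y(x))\,d\dot\gamma(x)=-\beta\sum_Jc_J\int\Big(\prod_{j\in J}(-\partial_j)F\Big)(y(X))\,d\gamma^m_R(X)\tag{5}$$
for every smooth $F$ on $\mathbb R^N$ that is bounded on $[0,\infty)^N$ together with each of its derivatives.

For $F(y)=e^{-s\cdot y}$ with $s\ge0$, both sides equal $-\beta\dot P(s)P_0(s)^{-\beta-1}$, because $m\beta=\beta+1$. Both sides are holomorphic in $\{\operatorname{Re}s_j>0\text{ for all }j\}$ and continuous on its closure. So they also agree for $s\in i\mathbb R^N$. Fourier inversion gives (5) for $F\in C_c^\infty$. A cutoff and dominated convergence give the claim.

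Now take $F(y)=\exp(-\sum_jp_j(y_j))$, where each $p_j$ is smooth and real, and it and all its derivatives are bounded on $[0,\infty)$. Then
$$\sum_Jc_J\prod_{j\in J}(-\partial_j)F=F\cdot\dot P\big(p_1'(y_1),\dots,p_N'(y_N)\big).$$
By Lemma 5, identity (5) is exactly (4) for $V=\sum_jp_j(|v_j^*x|^2)$.

*Step 2: compactly supported $V$.* Since $V$ is real and even,
$$V(x)=\int a(v)\cos(\operatorname{Re}v^*x)\,dv$$
for a real Schwartz function $a$. Averaging over unit scalars $\omega$ gives
$$V(x)=\int a(v)\,p(|v^*x|^2)\,dv,\qquad p(y)=\operatorname*{mean}_{|\omega|=1}\cos(\sqrt y\operatorname{Re}\omega).$$
Like $\cos\sqrt y$, the function $p$ is entire, and it and all its derivatives are bounded on $[0,\infty)$. By Lemma 5 and differentiation under the integral,
$$h_V(X)=\int a(v)\,p(|v^*X|^2)\,dv,\qquad A_V(X)=\int a(v)\,p'(|v^*X|^2)\,vv^*\,dv .$$
Let $V_k$ be the Riemann sum for $V$ over the lattice of mesh $1/k$, restricted to $|v|\le k$. Then $V_k$, $h_{V_k}$ and $A_{V_k}$ are uniformly bounded and converge pointwise to $V$, $h_V$ and $A_V$. Step 1 and dominated convergence give (4).

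*Step 3: general $V$.* Let $V_k(x)=\chi(x/k)V(x)$, where $\chi\in C_c^\infty$ is radial and equals $1$ near $0$. By (3), uniformly in $k\ge1$,
$$|V_k(x)|\le C'(1+|x|)^{3/2},\quad |h_{V_k}(X)|\le C'(1+|X|)^{3/2},\quad |A_{V_k}(X)|\le C'(1+|X|)^{1/2}.$$
Dominated convergence again gives (4). ∎

## 4. Proof of Theorem 1

Call $V$ *regular* if it is smooth and invariant, satisfies (3), and has $V\ge0$ and $HV\succeq0$. Let $\mathcal A_{\mathbb F}$ be the $L^1(\gamma_I)$-closure of the functions $e^{-V}$ with $V$ regular.

These functions take values in $[0,1]$. Their convergence in $L^1(\gamma_I)$ therefore implies convergence in $L^1$ of every finite absolutely continuous measure. The class $\mathcal A_{\mathbb F}$ contains $0$ and is preserved by invertible linear changes of variable. Its members have invariant Borel representatives.

**Lemma 7.** Pseudoconvex weights belong to $\mathcal A_{\mathbb C}$. Indicators of symmetric convex sets belong to $\mathcal A_{\mathbb R}$.

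*Proof.* For a nonempty symmetric convex set $K$, use radial mollifications of $k\,d_K$ and let $k\to\infty$.

For the complex case we use Kiselman's minimum principle [9]. Let $U\subset\mathbb C^n\times\mathbb C$ be pseudoconvex, invariant under imaginary translations of the last variable $\zeta$, and with convex fibres. If $u$ is psh on $U$, bounded below and independent of $\operatorname{Im}\zeta$, then $\inf_\zeta u(z,\zeta)$ is psh on the projection of $U$.

Given $f=1_\Omega e^{-V}$, apply this to $V(e^\zeta z)-k\operatorname{Re}\zeta$ on
$$U=\{(z,\zeta):\operatorname{Re}\zeta<0,\ e^\zeta z\in\Omega\}.$$
This set is pseudoconvex, and its fibres are nonempty half-planes. Thus
$$V_k(z)=\inf\{V(sz)-k\log s:\ 0<s<1,\ sz\in\Omega\}$$
is psh on $\mathbb C^n$. It is circular and nonnegative. Since $V$ is bounded near $0$, we have $V_k(z)=O(\log(2+|z|))$. Radial mollifications of $V_k$ are therefore regular, and $e^{-V_k}\in\mathcal A_{\mathbb C}$.

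For $z\in\Omega$, the function $t\mapsto V(e^tz)$ is finite and convex near $0$, hence continuous there. Together with $V\ge0$, this gives $V_k(z)\to V(z)$. If the Minkowski functional $\rho$ of $\Omega$ satisfies $\rho(z)>1$, then $V_k(z)\ge k\log\rho(z)\to\infty$. The remaining set $\{\rho=1\}$ meets each ray at most once, so it is null. Hence $e^{-V_k}\to f$ almost everywhere. ∎

Theorem 1 now follows from the next statement. For $\mathbb F=\mathbb R$, its monotonicity assertion is Royen's.

**Proposition 8.** The conclusions of Theorem 1 hold over either field, for all $f,g\in\mathcal A_{\mathbb F}$ and $(Z_1,Z_2)\sim\gamma_{R_\tau}$.

*Proof.* The statement is unchanged by invertible linear changes of variable within each block. So assume $R_{11}=I$, $R_{22}=I$ and $R_{12}=C$, where $\|C\|\le1$.

The laws of $Z_1$ and $Z_2$ do not depend on $\tau$. Approximating $f,g$ in $L^1$ by continuous $[0,1]$-valued functions therefore approximates $\Psi$ uniformly. Hence $\Psi$ is continuous.

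If $u^*Cw=0$ on $E_f\times E_g$, then the projections of $Z_1$ onto $E_f$ and of $Z_2$ onto $E_g$ are independent. In that case $\Psi$ is constant. We prove the other alternative in three steps.

*Step 1: a positive matrix attached to $f$.* For $\Sigma\succ0$, define the Hermitian matrix $Q_f(\Sigma)$ by
$$\frac d{dt}\Big|_0\int f\,d\gamma_{\Sigma+tB}=-\beta\operatorname{tr}\big(BQ_f(\Sigma)\big)\qquad\text{for all Hermitian }B.$$
For $A\succeq0$, put
$$M_\Sigma(A)=A^{1/2}\operatorname{adj}\big(I+A^{1/2}\Sigma A^{1/2}\big)A^{1/2}\succeq0 .$$
Then $\frac d{dt}|_0\det(I+(\Sigma+tB)A)=\operatorname{tr}(BM_\Sigma(A))$. So for $f=e^{-V}$ with $V$ regular, Proposition 6 gives
$$Q_f(\Sigma)=\int e^{-h_V}M_\Sigma(A_V)\,d\gamma_\Sigma^m .\tag{6}$$

The adjugate is monotone on positive definite matrices. Indeed, for a unit vector $w$, the number $w^*\operatorname{adj}(P)w$ is the determinant of the compression of $P$ to $w^\perp$. Hence $M_\Sigma(A)$ increases with $\Sigma$. Comparing densities also gives
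$$\gamma^m_\Sigma\ge(\det\Sigma'/\det\Sigma)^{\beta+1}\gamma^m_{\Sigma'}\qquad(0\prec\Sigma'\preceq\Sigma).\tag{7}$$
Consequently
$$Q_f(\Sigma)\succeq(\det\Sigma'/\det\Sigma)^{\beta+1}Q_f(\Sigma')\succeq0 .\tag{8}$$
By definition, the entries of $Q_f(\Sigma)$ are integrals of $f$ against fixed finite absolutely continuous measures. So (8) extends to all $f\in\mathcal A_{\mathbb F}$.

*Step 2: a lower bound for $\Psi'$.* Fix $0<\tau<1$ and put $\varepsilon=1-\tau$. For $A_1,A_2\succeq0$, let $N_j=A_j(I+A_j)^{-1}$. The Schur complement formula gives
$$\det\big(I+R_\tau(A_1\oplus A_2)\big)=\det(I+A_1)\det(I+A_2)\prod_{i=1}^{n_1}(1-\tau^2\lambda_i),$$
where the $\lambda_i\in[0,1]$ are the eigenvalues of $N_1^{1/2}CN_2C^*N_1^{1/2}$. Since $M_I(A_j)=\det(I+A_j)N_j$, differentiation yields
$$-\partial_\tau\det\big(I+R_\tau(A_1\oplus A_2)\big)\ge2\tau(1-\tau^2)^n\operatorname{tr}\big(M_I(A_1)\,C\,M_I(A_2)\,C^*\big).\tag{9}$$

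Let $f=e^{-V_1}$ and $g=e^{-V_2}$ with $V_1,V_2$ regular. For $V(x_1,x_2)=V_1(x_1)+V_2(x_2)$, we have
$$h_V(X)=h_{V_1}(X_1)+h_{V_2}(X_2),\qquad A_V(X)=A_{V_1}(X_1)\oplus A_{V_2}(X_2),$$
where $X_1,X_2$ are the row blocks of $X$. Both diagonal blocks of $A_V$ are positive semidefinite.

Insert (9) into (4), and use $M_I\succeq M_{\varepsilon I}$. Since $R_\tau\succeq\varepsilon I$ and $\det R_\tau\le1$, inequality (7) gives $\gamma_{R_\tau}^m\ge\varepsilon^{n(\beta+1)}\gamma^m_{\varepsilon I}$. Under $\gamma^m_{\varepsilon I}$ the blocks $X_1,X_2$ are independent. By (6),
$$\Psi'(\tau)\ge2\beta\tau(1-\tau^2)^n\varepsilon^{n(\beta+1)}\,\big\|Q_f(\varepsilon I)^{1/2}\,C\,Q_g(\varepsilon I)^{1/2}\big\|_{\rm HS}^2 .\tag{10}$$
Both sides are continuous under our approximation, so (10) holds for all $f,g\in\mathcal A_{\mathbb F}$.

*Step 3: $\ker Q_f(\Sigma)\subset I_f$.* Suppose $Q_f(\Sigma)v=0$. By (8), $v^*Q_f(\Sigma')v=0$ whenever $0\prec\Sigma'\preceq\Sigma$. Choose $t>0$ with $tvv^*\preceq\Sigma/2$. Then
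$$\int f\,d\gamma_{\Sigma'+tvv^*}=\int f\,d\gamma_{\Sigma'}\qquad(0\prec\Sigma'\prec\Sigma/2).$$
Put $f_t(x)=Ef(x+\sqrt t\,\xi v)$, where $\xi$ is a scalar of law $\gamma_1$. The last identity says that
$$\int (f_t-f)(x)\,e^{-x^*Tx}\,dx=0$$
for all $T$ in a nonempty open set of positive definite matrices.

The bounded function $f_t-f$ is invariant, so it is a function of $xx^*$. Uniqueness of the Laplace transform on Hermitian matrices gives $f_t=f$ almost everywhere. Iterating, $f_{kt}=f$ almost everywhere for every $k\in\mathbb N$. For a fixed scalar $\zeta$, the total variation distance between the laws of $\sqrt{kt}\,\xi$ and $\zeta+\sqrt{kt}\,\xi$ tends to zero. Hence $f(\cdot+\zeta v)=f$ almost everywhere, that is, $v\in I_f$.

By Step 3, the ranges of $Q_f(\varepsilon I)$ and $Q_g(\varepsilon I)$ contain $E_f$ and $E_g$. So the right side of (10) is positive unless $u^*Cw=0$ on $E_f\times E_g$. ∎

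## 5. Proofs of Theorems 2 and 3

We use two settings.

- **Diagonal:** $\mathcal L$ is the cone of nonnegative diagonal matrices, $\mathbb F=\mathbb C$, and $q(z)=\operatorname{diag}(|z_i|^2)$.
- **Block:** $\mathcal L$ is the cone of real positive semidefinite matrices $Y_1\oplus Y_2$, $\mathbb F=\mathbb R$, and $q(z)=z_1z_1^{\mathsf T}\oplus z_2z_2^{\mathsf T}$ for $z=(z_1,z_2)\in\mathbb R^{n_1}\times\mathbb R^{n_2}$.

In both settings, $\operatorname{tr}(Tq(z))=z^*Tz$ for $T\in\mathcal L$. For real $R\succ0$, let $\mu_{a,R}$ be the probability measure on $\mathcal L$, if it exists, with
$$\int e^{-\operatorname{tr}TY}d\mu_{a,R}(Y)=\det(I+RT)^{-a}\qquad(T\in\mathcal L).$$
This measure charges every neighbourhood of $0$, because its transform at $T=tI$ decays at most polynomially. The two block marginals of $\mu_{a,R_\tau}$ do not depend on $\tau$, and they are independent at $\tau=0$.

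**Lemma 9 (after Royen [2]).** The measure $\mu_{a,R}$ exists if $2a\in\{0,1,2,\dots\}$. It also exists if $2a>\max(n_1,n_2)-1$ in the block setting, and if $2a>\lfloor(n-1)/2\rfloor$ in the diagonal setting.

*Proof.* The integer case follows from Gaussian samples. For the block case we use the noncentral Wishart law [10]. For $k\times k$ matrices $\Sigma\succ0$ and $\Delta\succeq0$, and $2a>k-1$, there is a law on positive semidefinite matrices with Laplace transform
$$\det(I+\Sigma T)^{-a}\exp\big(-\operatorname{tr}[T(I+\Sigma T)^{-1}\Delta]\big).$$
Put $B=R_{12}R_{22}^{-1}$ and $\Sigma=R_{11}-BR_{21}$. Draw $Y_2$ from this law with parameters $(R_{22},0)$. Given $Y_2$, draw $Y_1$ with parameters $(\Sigma,BY_2B^{\mathsf T})$. The joint transform is
$$\Big[\det(I+\Sigma T_1)\det\big(I+R_{22}(T_2+B^{\mathsf T}T_1(I+\Sigma T_1)^{-1}B)\big)\Big]^{-a}.$$
For $a=\frac12$, the same computation is ordinary Gaussian conditioning, so the bracket equals $\det(I+RT)$.

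For the diagonal case, apply the block case with sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$, and keep the diagonal. ∎

The next lemma lets us freeze everything except one Gaussian vector.

**Lemma 10.** Suppose $\mu_{\alpha-\beta,R_\tau}$ exists for all $\tau\in[0,1]$. For a bounded Borel function $F$ on $\mathcal L$, put $\Psi_Y(\tau)=\int F(Y+q(z))\,d\gamma_{R_\tau}(z)$. Then, for $0\le s<t\le1$,
$$\int F\,d\mu_{\alpha,R_t}-\int F\,d\mu_{\alpha,R_s}=\frac\alpha\beta\int_s^t\!\!\int\Psi_Y'(\tau)\,d\mu_{\alpha-\beta,R_\tau}(Y)\,d\tau .\tag{11}$$

*Proof.* The measure $\mu_{\alpha,R_\tau}$ exists by convolution. The map $\tau\mapsto\mu_{\alpha-\beta,R_\tau}$ is weakly continuous, and the signed measures $\partial_\tau\gamma_{R_\tau}$ have uniformly bounded total variation. So each side of (11) is the integral of $F$ against a finite signed measure on $\mathcal L$.

It therefore suffices to take $F(Y)=e^{-\operatorname{tr}TY}$ with $T\in\mathcal L$. With $P_\tau=\det(I+R_\tau T)$, the claim becomes
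$$\partial_\tau P_\tau^{-\alpha}=\frac\alpha\beta\,P_\tau^{-(\alpha-\beta)}\,\partial_\tau P_\tau^{-\beta},$$
which is the chain rule. ∎

### Proof of Theorem 2

Use the diagonal setting, where $\beta=1$. By Lemma 9, the hypothesis on $\alpha$ ensures that $\mu_{\alpha-1,R_\tau}$ exists.

*Monotonicity.* For a lower weight $f$ on $(0,\infty)^k$ and $y\in[0,\infty)^k$, put
$$f_y(z)=f(y_1+|z_1|^2,\dots,y_k+|z_k|^2).$$
We claim that $f_y\in\mathcal A_{\mathbb C}$. We may assume $f\not\equiv0$. The function $W(s)=-\log f(e^{s_1},\dots,e^{s_k})$ is convex, nondecreasing and $[0,\infty]$-valued. Its Lipschitz approximations
$$W_l(s)=\inf_r\{W(s-r)+l|r|\}$$
are finite and have the same properties. They converge to $W$ off the boundary of $\{W<\infty\}$, which is a null set.

A convex nondecreasing function of psh functions is psh. So, for $\delta>0$,
$$z\mapsto W_l\big(\log(\delta+y_1+|z_1|^2),\dots,\log(\delta+y_k+|z_k|^2)\big)$$
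is nonnegative, circular and psh. Apply Lemma 7, then let $\delta\to0$ and $l\to\infty$. This proves the claim.

Take $F=f\otimes g$ in (11). By Proposition 8, $\Psi_y'(\tau)\ge0$ for every $y$ and every $\tau\in(0,1)$. This proves monotonicity.

*Strictness.* The subspace $I_{f_y}$ is invariant under separate rotations of the coordinates, so it is a coordinate subspace. Hence $e_i\in E_{f_y}$ exactly when $f(y+\cdot)$ depends on $x_i$.

Translation is continuous in $L^1_{\rm loc}$, and functions independent of $x_i$ form a closed subspace. So if $f$ depends on $x_i$, then $f(y+\cdot)$ does too for all $y$ near $0$. The same applies to $g$ and $x_j$. If $r_{ij}\ne0$, Proposition 8 gives $\Psi_y'>0$ on $(0,1)$ for all $y$ in a neighbourhood of $0$. Every $\mu_{\alpha-1,R_\tau}$ charges this neighbourhood, so (11) is positive.

*Failure for $\frac12\le\alpha<1$.* Take a $3\times3$ correlation matrix with
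$$r_{12}=\rho\in(\alpha,1),\qquad r_{13}=-r_{23}=b,\qquad 0<2b^2<1-\rho .$$
It is positive definite, and $\Gamma_3(\alpha,R)$ exists by Lemma 9. Expanding $-\alpha\log\det(I-RT)$ shows that $EX_i=\alpha$ and $\operatorname{Cov}(X_i,X_j)=\alpha r_{ij}^2$, and that the third joint cumulant is $2\alpha r_{12}r_{13}r_{23}$. Therefore
$$\operatorname{Cov}(X_1X_2,X_3)=2\alpha b^2(\alpha-\rho)<0 .$$
By Hoeffding's covariance identity, (1) fails for $K_1=\{x_1x_2\le s\}$ and $K_2=\{x_3\le t\}$ for some $s,t>0$. ∎

### Proof of Theorem 3

Use the block setting, where $\beta=\frac12$, and put $\alpha=\nu/2$. Then $S_{11}\oplus S_{22}$ has law $\mu_{\alpha,R_\tau}$. Either $\nu-1$ is a nonnegative integer, or
$$\nu-1>n-2\ge\max(n_1,n_2)-1 .$$
In both cases $\mu_{\alpha-1/2,R_\tau}$ exists by Lemma 9.

Take $F=1_{\mathcal K_1}\otimes1_{\mathcal K_2}$. The sections $\{x:Y_j+xx^{\mathsf T}\in\mathcal K_j\}$ are symmetric and convex. Lemma 7 and Proposition 8 give $\Psi_Y'\ge0$, and (11) proves monotonicity.

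For (2), let the first block be $J_1\cup\dots\cup J_k$. For $Y\succeq0$,
$$\det(Y_J+x_Jx_J^{\mathsf T})=\det Y_J+x_J^{\mathsf T}\operatorname{adj}(Y_J)\,x_J$$
is a convex function of $x$. Sets defined by upper bounds on principal minors therefore have convex sections. Comparing $\tau=1$ with $\tau=0$ gives (2).

Finally, let $\nu>n-1$. Each $Y_{J_i}$ is Wishart with $\nu-1>|J_i|-1$ degrees of freedom, so it is almost surely nonsingular. With positive probability, $\det Y_{J_i}<t_i$ for all $i$. On this event both sections are bounded with nonempty interior, so their indicators $f,g$ have $I_f=\{0\}$ and $I_g=\{0\}$. If $R_{12}\neq0$, Proposition 8 makes (11) positive. ∎

## 6. Proof of Theorem 4

This section is independent of Sections 3–5. It combines the Hopf–Cole transform with a sup-convolution of Lasry–Lions type, which removes the gradient term from the resulting equation.

Put $\kappa=1/(2\lambda)$. Let $V$ be smooth, even, convex and Lipschitz on $\mathbb R^n$, with $\nabla^2V\preceq I/\delta$ for some $\delta>0$. Its Moreau envelope is
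$$V^\kappa(x)=\min_y\Big\{V(y)+\frac{|x-y|^2}{2\kappa}\Big\}.$$
This function is smooth, even, convex and Lipschitz. At $x=y+\kappa\nabla V(y)$, its Hessian is $\nabla^2V(y)(I+\kappa\nabla^2V(y))^{-1}\preceq I/(\kappa+\delta)$.

For $0\le s\le1$, define
$$U(s,x)=-\log Ee^{-V^\kappa(x+\sqrt s\,G)} .$$
This function is continuous, and it is even and uniformly Lipschitz in $x$. For $s>0$ it is smooth and solves
$$\partial_sU=\tfrac12\Delta U-\tfrac12|\nabla U|^2 .$$
By Prékopa's theorem, it is convex in $x$.

We also have $\nabla^2U=I/s-\Sigma/s^2$, where $\Sigma$ is the covariance matrix of the probability density proportional to $e^{-\Theta(y)}$, with $\Theta(y)=V^\kappa(y)+|y-x|^2/(2s)$. The Cramér–Rao inequality $\Sigma\succeq(E\nabla^2\Theta)^{-1}$ gives
$$0\preceq\nabla^2U\preceq I/(\kappa+\delta+s).\tag{12}$$

Write $r=\kappa+s$ and set
$$u_V(s,a)=\max_x\Big\{U(s,x)-\frac{|x-a|^2}{2r}\Big\}.$$
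By (12), the function being maximized is strongly concave. Its unique maximizer satisfies $x=a+r\nabla U(s,x)$. Thus $u_V$ is continuous, uniformly Lipschitz in $a$, and smooth for $s>0$. Moreover,
$$u_V(0,a)=V(a),\qquad u_V(1,0)=-\log Ee^{-V^\kappa(G)} .\tag{13}$$
The first identity holds because $V^\kappa(x)\le V(a)+|x-a|^2/(2\kappa)$, with equality at $x=a+\kappa\nabla V(a)$. The second holds because evenness places the maximizer at $x=0$.

Differentiating at the maximizer gives
$$\partial_su_V=\partial_sU+\tfrac12|\nabla U|^2=\tfrac12\Delta U,\qquad\nabla^2u_V=\nabla^2U\,(I-r\nabla^2U)^{-1}\succeq0 .$$
Therefore
$$\partial_su_V=\tfrac12\Phi_r(\nabla^2u_V),\qquad\text{where }\Phi_r(A)=\operatorname{tr}\big(A(I+rA)^{-1}\big).\tag{14}$$
The function $\Phi_r$ is increasing on positive semidefinite matrices. It is also subadditive, a case of Rotfel'd's inequality. Indeed, $P=(I+rA+rB)^{-1}$ is at most both $(I+rA)^{-1}$ and $(I+rB)^{-1}$, so
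$$\Phi_r(A+B)=\operatorname{tr}(AP)+\operatorname{tr}(BP)\le\Phi_r(A)+\Phi_r(B).$$

Let $W$ be a second function with the properties of $V$. For $\varepsilon>0$, put
$$w(s,a)=u_{V+W}-u_V-u_W-\varepsilon\big(|a|^2+(n+1)s\big).$$
By the Lipschitz bounds, $w$ attains its maximum on $[0,1]\times\mathbb R^n$. At a maximum point with $s>0$, we would have $\partial_sw\ge0$ and
$$\nabla^2u_{V+W}\preceq\nabla^2u_V+\nabla^2u_W+2\varepsilon I .$$
But then (14) and the two properties of $\Phi_r$ give
$$\partial_sw\le\tfrac12\Phi_r(2\varepsilon I)-\varepsilon(n+1)\le-\varepsilon,$$
a contradiction. So the maximum occurs at $s=0$, where $w\le0$. Evaluating $w\le0$ at $(1,0)$, using (13) and letting $\varepsilon\to0$, we obtain
$$Ee^{-(V+W)^\kappa(G)}\ge Ee^{-V^\kappa(G)}\;Ee^{-W^\kappa(G)} .$$

By uniform approximation with radial mollifications, this inequality also holds for $V=k\,d_K$ and $W=k\,d_L$. As $k\to\infty$, the three Moreau envelopes increase to $\lambda d_{K\cap L}^2$, $\lambda d_K^2$ and $\lambda d_L^2$. Indeed, they are bounded above by these functions, and their minimizers stay bounded and accumulate only in $K\cap L$, $K$ and $L$, respectively. Dominated convergence completes the proof. ∎
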